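# The spectral edge of Weil–Petersson random surfaces with cusps

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Weil–Petersson random hyperbolic surface of genus $g$ with $n=o(\sqrt g)$ cusps is known to have spectral gap at least $\frac14-((1+n^2)/g)^c$, for an unspecified $c>0$. We prove a tail bound with explicit exponents for every $n$. For closed surfaces it gives the gap $\frac14-g^{-1/6+o(1)}$. For $g^{\alpha}\le n=o(\sqrt g)$ with $\alpha>\frac7{15}$, we show that $\frac14-\lambda_1$ has exact order $n^2/g$ and a Fréchet limit law, and that the eigenvalues below $\frac14$ are asymptotically Poisson.

## 1. Introduction

Let $\mathbb P_{g,n}$ be the Weil–Petersson probability measure on the moduli space of hyperbolic surfaces of genus $g$ with $n$ labelled cusps. Let $0=\lambda_0<\lambda_1\le\cdots$ be the Laplace eigenvalues below $\frac14$. Put $\lambda_1=\frac14$ if there is no nonzero one.

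### Previous results

The lower bounds in this list hold with probability tending to $1$ as $g\to\infty$.

- For $n=O(g^\alpha)$ with $\alpha<\frac12$, Hide [Hi] proved $\lambda_1\ge\frac14-(\frac{2\alpha+1}4)^2-\varepsilon$. He, Wu and Xue [HWX] improved this to $\frac14-(\frac1{6(1-\alpha)})^2-\varepsilon$.
- For $n=0$, Anantharaman and Monk [AM] proved $\lambda_1\ge\frac14-\varepsilon$. Hide, Macera and Thomas [HMT] proved $\lambda_1\ge\frac14-O(g^{-c})$ with an unspecified $c>0$.
- For $n=o(\sqrt g)$, Huang [Hu] proved $\lambda_1\ge\frac14-\varepsilon$. The strongest bound, due to He, Hide, Macera, Thomas, Wu and Zhang [H+], is
$$\lambda_1\ge\frac14-\Big(\frac{1+n^2}{g}\Big)^c\qquad\text{for an unspecified }c>0.\tag{1.1}$$
- For $n\asymp\sqrt g$, small eigenvalues occur with positive probability (Shen and Wu [SW]). For $n/\sqrt g\to c\in(0,\infty)$, Wang et al. [W+] show that the unrescaled spectrum in $(0,\frac14)$ has a Poisson limit, generated by geodesics that cut off two cusps.

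### New results

**Theorem 1.** There is an absolute constant $C$ such that for all $g\ge2$, $n\ge0$ and $0<\varepsilon<\frac14$,
$$\mathbb P_{g,n}\Big(\lambda_1\le\frac14-\varepsilon\Big)\le C\frac{n^2}{g\varepsilon}+C(\log g)^9\Big(\frac n{g\varepsilon^5}+\frac1{g\varepsilon^6}\Big).$$

In particular, if $n=O(g^\alpha)$ with $0\le\alpha<\frac12$, then with probability tending to $1$,
$$\lambda_1\ge\frac14-\frac{(\log g)^2}{g^{\kappa(\alpha)}},\qquad \kappa(\alpha)=\min\Big\{\frac16,\ \frac{1-\alpha}5,\ 1-2\alpha\Big\}.$$
This includes closed surfaces. Theorem 1 also gives (1.1) for every $c<\frac16$. For $n\ge g^{4/9}\log g$ it gives the exponent $1$:
$$\mathbb P_{g,n}\big(\tfrac14-\lambda_1\ge xn^2/g\big)\le C/x\qquad(x\ge1).$$
The next theorem shows that the scale $n^2/g$ is the true one.

**Theorem 2.** Fix $\alpha>\frac7{15}$ and let $g^\alpha\le n=o(\sqrt g)$. As $g\to\infty$, the points
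$$\frac{n^2}{8\pi^2g\,(\frac14-\lambda_j)},\qquad 0<\lambda_j<\tfrac14,$$
converge in distribution to a Poisson process of intensity $1$ on $[0,\infty)$. In particular, for every $x>0$,
$$\mathbb P_{g,n}\Big(\lambda_1\ge\frac14-x\,\frac{n^2}{8\pi^2g}\Big)\longrightarrow e^{-1/x}.$$

We do not claim that $\frac16$, $\frac49$ or $\frac7{15}$ is optimal. For closed surfaces the expected exponent is $\frac23$ [HMT].

### Method

We use the polynomial method of [CGTV, CGV, MPV], which was adapted to this model in [HMT, Hu, H+]. Interpolation in $n$ also appears in [Hu], and the role of two-cusped pairs of pants is known from [SW, W+]. We add three ingredients.

1. We run the Mirzakhani–Zograf induction [MZ] in a Banach algebra. This gives a short proof of single-factorial remainder bounds for all coefficients of the volume polynomials. For $V_{g,n}$ itself, such bounds are obtained differently in [W+].
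2. We compute the terms of top degree in $n$ exactly.
3. We use a second moment to match eigenvalues with two-cusped pairs of pants.

Throughout, $C$ and $c$ are positive absolute constants that may change from line to line. Numbered constants are fixed.

## 2. Expansions of volumes

### 2.1 Known facts

Put $\chi(p,m)=2p-2+m$. Write the orbifold Weil–Petersson volumes as
$$V_{p,m}(\ell)=\sum_{d\in\mathbb N^m}[d]_{p,m}\prod_{j}\frac{(\ell_j/2)^{2d_j}}{(2d_j+1)!},\qquad V_{p,m}=V_{p,m}(0).\tag{2.1}$$
Brackets are symmetric in $d$. They are zero if an index is negative or if $\chi\le0$. Set
$$U_{p,m}(d)=\frac{[d]_{p,m}}{V_{p,m}},\qquad T_{p,m}=\frac{4\pi^2\chi(p,m)V_{p,m}}{V_{p,m+1}},\qquad S_{p,m}=\frac{V_{p-1,m+2}}{V_{p,m}}.$$
We use the following facts from [Mi2, §3] and [MZ, Theorem 1.2].

- **(V1)** $0\le U_{p,m}(d)\le1$, and $[d]_{p,m}=0$ for $|d|>3p-3+m$. In particular $V_{p,m}(\ell)\le V_{p,m}\prod_j\frac{\sinh(\ell_j/2)}{\ell_j/2}$.
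- **(V2)** $c\le T_{p,m}\le C$ and $S_{p,m}\le C$. Moreover $S_{p,m}\le1$ for $m\ge2$.
- **(V3)** For fixed $m$, $V_{p,m}\asymp(4\pi^2)^\chi(\chi-1)!/\sqrt\chi$, where $\chi=\chi(p,m)$.

We also use three recursions, recorded in [Mi2, §3], and only for large $p$. The first is
$$T_{p,m}=\sum_{l\ge1}\frac{2(-1)^{l-1}l\pi^{2l}}{(2l+1)!}\,U_{p,m+1}(l,0,\dots,0),\tag{R1}$$
where the coefficients sum to $1$. The second, for $m\ge2$, is
$$S_{p,m}=U_{p,m}(1,0,\dots,0)-6\sum_{\substack{p_1+p_2=p\\ I\sqcup I'=\{3,\dots,m\}}}\frac{V_{p_1,|I|+2}V_{p_2,|I'|+2}}{V_{p,m}}.\tag{R2}$$
The third is the difference of two instances of Mirzakhani's recursion. With certain constants $0<z_l\le C4^{-l}$,
$$\begin{aligned}[d]_{p,m}-[d+e_1]_{p,m}=\sum_{l\ge0}z_l\Big(&8\sum_{j=2}^m(2d_j+1)[d_1+d_j+l-1,d_{\ne1,j}]_{p,m-1}\\&+16\sum_{k_1+k_2=d_1+l-2}[k_1,k_2,d_{\neq1}]_{p-1,m+1}\\&+16\sum_{k_1+k_2=d_1+l-2}\ \sum_{\substack{p_1+p_2=p\\ I\sqcup I'=\{2,\dots,m\}}}[k_1,d_I]_{p_1,|I|+1}[k_2,d_{I'}]_{p_2,|I'|+1}\Big).\end{aligned}\tag{R3}$$
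Finally, if $p'\le p$ and $s=\chi(p,m)-\chi(p',m')\ge0$, then telescoping gives
$$\frac{V_{p',m'}}{V_{p,m}}=\prod_{j=0}^{s-1}\frac{T_{p',m'+j}}{4\pi^2\chi(p',m'+j)}\prod_{j=0}^{p-p'-1}S_{p-j,m+2j}.\tag{2.2}$$

### 2.2 Splittings

Let $p\ge2$, $m\le p$ and $\chi=\chi(p,m)$. Fix integers $b_1,\dots,b_q\ge1$, a total genus $\bar p\le p$, and a set of labels. A *splitting* consists of genera $p_1+\dots+p_q=\bar p$ and a distribution of the labels among $q$ pieces. If piece $v$ receives $a_v$ labels, we require $\chi_v:=\chi(p_v,a_v+b_v)\ge1$. We consider three cases.

- (I) The sum in (R2): $q=2$, $b_v=2$, $\bar p=p$, with $m-2$ labels.
- (II) The last sum in (R3): $q=2$, $b_v=1$, $\bar p=p$, with $m-1$ labels.
- (III) The ways to cut a surface of type $(p,m)$ along a nonempty multicurve with a prescribed dual graph. The $b_v$ are the valences and the labels are the $m$ cusps.

We have $\sum\chi_v=\chi$ in cases I and III, and $\sum\chi_v=\chi-1$ in case II. Put $q^*=0$ in cases I and II, and $q^*=q-1$ in case III.

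The *weight* of a splitting is $\prod_vV_{p_v,a_v+b_v}/V_{p,m}$, and its *defect* is $s=\chi-\max_v\chi_v$. Let $W_s$ be the total weight of the splittings of defect $s$. For $s\le p/4$ the largest piece is unique, and we call the others *small*. Let $W_s'$ be the sum, over the same splittings, of the product of the volumes of the small pieces.

The next lemma is a variant of [H+, Lemma 2.8].

**Lemma 2.1.** For $s\le p/4$ we have $W_s'\le C^s(m+s)^{s+q^*}$. There is $c_0>0$ such that, if $k\ge1$ and $m\log(2q)+q\log p+k\le c_0p$, then
$$\sum_{s\ge k}sW_s\le(m+k+q)^{q^*}\Big(\frac{C(m+k)}p\Big)^k.$$

*Proof.* By (V2) and (V3),
$$V_{p',m'}\le C(4\pi^2)^{\chi'}\chi'!\quad(\chi'=\chi(p',m')),\qquad V_{p,m}\ge C^{-m-1}p^{-2}(4\pi^2)^\chi\chi!.\tag{2.3}$$
For the first bound, use $S\le1$ to reduce to $m'\le3$. For the second, use $T\le C$ to reduce to $m=0$.

We have $q-1\le s$ and $a_v\le\chi_v+1$. So there are at most $C^s$ choices for the index of the largest piece and the pairs $(\chi_v,a_v)$ of the small pieces. These choices determine the genera. The labels can then be distributed in at most $\prod_{v\text{ small}}m^{a_v}/a_v!$ ways. Now use (2.3) and the inequality $u!\,m^a/a!\le(m+u)^u$ for $a\le u$. Take $u=s$ in cases I and II, and $u=\chi_v+1$ in case III. This proves the bound on $W'_s$.

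By (2.2) and (V2), $W_s\le C(C/p)^sW_s'$ for $s\le p/4$. Also $(m+s)^{q^*}\le(m+k+q)^{q^*}e^s$. Hence
$$sW_s\le(m+k+q)^{q^*}\big(C(m+s)/p\big)^s\qquad(k\le s\le p/4).$$
If $\eta$ is a small absolute constant and $c_0\le\eta$, these bounds decrease geometrically for $s\le\eta p$.

For larger $s$ we use $\prod\chi_v!\le2^{-s}\chi!$. To see this, add the pieces one at a time to a largest one and use $\binom{u+u'}{u'}\ge2^{u'}$ for $u'\le u$. In case II, include an extra part of size $1$. By (2.3), each weight is therefore at most $C^{q+m}p^22^{-s}$. There are at most $q^m(p+1)^q$ splittings. For small $c_0$, the terms with $s>\eta p$ thus sum to at most $e^{-cp}\le(k/cp)^k$. ∎

By (R3), (V1), (V2) and Lemma 2.1, for $m+1\le cp$ we have $0\le U(d)-U(d+e_1)\le C(m+|d|)/p$. Consequently
$$0\le1-U_{p,m}(d)\le\frac{C|d|(m+|d|)}p,\qquad T_{p,m}=1+O\Big(\frac{m+1}p\Big).$$
Insert this in (2.1) and (2.2). For fixed $k$ and $2k\le n=o(\sqrt g)$, uniformly for $\ell_j\le\log g$,
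$$\frac{V_{g,n-k}(\ell_1,\dots,\ell_k,0,\dots,0)}{V_{g,n}}=\frac{1+o(1)}{(8\pi^2g)^k}\prod_{j=1}^k\frac{\sinh(\ell_j/2)}{\ell_j/2}.\tag{2.4}$$

### 2.3 Expansions to all orders

Fix $R\ge1$. For a sequence $F=(F(g))_{g\ge R}$ and $k\ge0$, put
$$\|F\|_k=\sum_{j<k}|F_j|R^{-j}+\sup_{g\ge R}\Big(\frac gR\Big)^k\Big|F(g)-\sum_{j<k}F_jg^{-j}\Big|.$$
Here the $F_j$ are the unique numbers that make the supremum finite, and $\|F\|_k=\infty$ if there are none. They do not depend on $R$ or $k$. The sequences of finite norm form a Banach algebra, and
$$\|FF'\|_k\le\|F\|_k\|F'\|_k,\qquad\|F\|_k\le\|F\|_{k+1},\qquad\|g^{-s}F\|_k=R^{-s}\|F\|_{k-s}\quad(s\le k).$$
These properties follow by writing $F$ as a polynomial in $R/g\in(0,1]$ plus a bounded multiple of $(R/g)^k$.

Call a family of sequences indexed by $n\ge0$ *balanced* if, for every $j$, the coefficient of $g^{-j}$ is a polynomial in $n$ of degree at most $j$.

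**Proposition 2.2.** There are constants $C_0,C_1$ such that, for $i,m,k\ge0$ and $R\ge C_0\max(1,i+m+8k)$,
$$\|U_{g-i,m}(d)\|_k\le2e^{|d|},\qquad\|T_{g-i,m}\|_k\le C_1,\qquad\|S_{g-i,m}\|_k\le C_1.$$
For fixed $i$ and $d\in\mathbb N^b$, the families $U_{g-i,b+n}(d,0^n)$, $T_{g-i,n}$ and $S_{g-i,n}$ are balanced with constant term $1$.

*Proof.* Put $J=R/C_0$, $\beta_k=\frac12+k/J$ and $p=g-i$. Let $C_1\ge2$ bound $T$ and $S$ in (V2). We prove by induction:

$(H_k)$ If $i+m+8k\le J$, then $\|U_{p,m}(d)\|_k\le2e^{\beta_k|d|}$ and $\|T_{p,m}\|_k,\|S_{p,m}\|_k\le C_1$.

The statement $(H_0)$ follows from (V1) and (V2). Assume $(H_0),\dots,(H_k)$. The constants $C$ below do not depend on $C_0$, which we take large.

Suppose first that $i+m+8k+3\le J$, so that $\beta_{k+1}\le1$. Each term on the right of (R3), and each term of the sum in (R2), contains a large factor $[d']_{p',m'}$. This is the only bracket in the term, or the bracket of a largest piece. Its defect $s=\chi(p,m)-\chi(p',m')$ is at least $1$.

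If $s\le k+1$, then $p-p'\le s$ and $m'+s\le m+2s$. So $(H_{k+1-s})$ applies to $U_{p',m'}$ and to all the factors $T,S$ in (2.2). The factors $g/\chi(p',m'+j)$ have norm at most $1$, by a geometric series. Hence
$$\big\|[d']_{p',m'}/V_{p,m}\big\|_{k+1}\le2(C_1^2/R)^se^{\beta_k|d'|}.\tag{2.5}$$
The list of terms with $s\le k+1$, and their small factors, do not depend on $g\ge R$.

Divide (R3) by $V_{p,m}$ and fix $l$. We always have $|d'|\le|d|+l$.

- The first two sums have $s=1$. By (2.5) their norm is at most $C(m+|d|+l)R^{-1}e^{\beta_k(|d|+l)}$.
- In the last sum, (V1) shows that a splitting of defect $s$ gives at most $3s$ nonzero terms. By (2.5) and the bound on $W'_s$, those with $s\le k+1$ have total norm at most $\sum_{s\ge1}(CJ/R)^se^{\beta_k(|d|+l)}$.
- By Lemma 2.1, those with $s\ge k+2$ sum to at most $(CJ/g)^{k+2}$. Their sum therefore has norm at most $(CJ/R)^{k+2}$.

Since $\sum_lz_l(1+l)e^l<\infty$, we obtain
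$$\|U_{p,m}(d)-U_{p,m}(d+e_1)\|_{k+1}\le C\,\frac{J+|d|}R\,e^{\beta_k|d|}\le\frac C{C_0}e^{\beta_{k+1}|d|}.$$
Sum along a monotone lattice path from $0$ to $d$. The sum is geometric because $\beta_{k+1}\ge\frac12$, so
$$\|U_{p,m}(d)-1\|_{k+1}\le(C/C_0)\,e^{\beta_{k+1}|d|}.$$
By (R1), $\|T_{p,m}-1\|_{k+1}\le C/C_0$ whenever $i+m+8k+4\le J$. Treating the sum in (R2) like the last sum in (R3) gives $\|S_{p,m}-1\|_{k+1}\le C/C_0$ whenever $m\ge2$ and $i+m+8k+3\le J$. For every $m\ge0$ we have
$$S_{p,m}=S_{p,m+2}\,\frac{T_{p-1,m+2}\,T_{p-1,m+3}}{T_{p,m}\,T_{p,m+1}}.\tag{2.6}$$
If $i+m+8(k+1)\le J$, all five factors on the right are within $C/C_0$ of $1$. Inverting by Neumann series proves $(H_{k+1})$.

The constant terms are $1$ because every term of defect $s\ge1$ is $O(1/g)$.

We prove that the families are balanced by induction on the order $j$, using (R3), (R1), (R2) and (2.6) in turn. Balanced series are closed under products, and under inversion when the constant term is nonzero. The factors $g/\chi$ are balanced. In (R2) and (R3), group together the terms in which $a$ of the last $n$ points are removed from the large factor. Such a group carries the factor $\binom nag^{-s}$, with $a\le s$ and $s\ge1$. For $n\ge a$ this multiplies a product of factors $U,T,S,g/\chi$, of which only coefficients of order less than $j$ are needed. For $n<a$ the group is empty and $\binom na=0$. So each group contributes a polynomial of degree at most $j$, valid for all $n\ge0$. The sums over $l$ converge for each $n$, and a pointwise limit of polynomials of degree at most $j$ is again such a polynomial. ∎

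## 3. Geodesic sums

Fix an even, nonnegative, nonzero $f_1\in C_c^\infty(-\frac12,\frac12)$. Let $f$ be the Fourier transform of $f_1*f_1$, normalised so that $f(i/2)=1$. Then:

- $0\le f\le f(0)<1$ on $\mathbb R$;
- $f$ decays rapidly in horizontal strips, and $|f(r)|\le f(i\eta)$ for $|\operatorname{Im}r|\le\eta$;
- $y\mapsto f(i\sqrt y)$ is a power series with positive coefficients, and so is a diffeomorphism $[0,\frac14]\to[f(0),1]$.

For a real function $\varphi$ on $[0,1]$ put $h_\varphi=f\cdot\varphi(f)$. Write $\|\varphi\|=\sup_{[0,1]}|\varphi|$ and $\|\varphi\|_\flat=\sup_{[0,f(0)]}|\varphi|$.

Let $\varphi$ be a polynomial of degree less than $L$. Then $\check h_\varphi(u)=\frac1{2\pi}\int h_\varphi(r)e^{-iru}dr$ is supported in $[-L,L]$ and bounded by $C\|\varphi\|_\flat$. Define
$$G_X(\varphi)=\sum_\gamma w_\varphi(\ell_\gamma),\qquad w_\varphi(\ell)=\sum_{k\ge1}\frac{\ell\,\check h_\varphi(k\ell)}{\sinh(k\ell/2)},$$
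where $\gamma$ runs over the unoriented primitive closed geodesics of $X$. We have
$$|w_\varphi(\ell)|\le C\|\varphi\|_\flat\,\log(2+1/\ell)\,(1+\ell)e^{-\ell/2}\,\mathbf 1_{\ell\le L}.\tag{3.1}$$

We will use the following theorem of [BMM], which extends a theorem of Otal and Rosas. A complete hyperbolic surface of finite type with Euler characteristic $-\chi<0$ has at most $\chi$ eigenvalues in $[0,\frac14]$, counted with multiplicity.

**Lemma 3.1.** Put $D(X)=g+n+\sum_{\ell_\gamma\le1}\log(2+1/\ell_\gamma)$. For every polynomial $\varphi$,
$$\Big|G_X(\varphi)-\sum_{0\le\lambda_j<1/4}h_\varphi\Big(i\sqrt{\tfrac14-\lambda_j}\Big)\Big|\le CD(X)\|\varphi\|_\flat.$$
In particular $|G_X(\varphi)|\le CD(X)\|\varphi\|$. There is $c_1>0$ such that $\mathbb E_{g,n}D^2\le Cg^2$ for $n+1\le c_1g$.

*Proof.* Let $\Phi$ be the scattering matrix, $\phi=\det\Phi$, and $h=h_\varphi$. The Selberg trace formula [Iw, Theorem 10.2] gives
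$$\sum_jh(r_j)+\frac1{4\pi}\int_{\mathbb R}h(r)\frac{-\phi'}\phi\Big(\frac12+ir\Big)dr=G_X(\varphi)+O\big((g+n)\|\varphi\|_\flat\big).$$
The sum is over all $L^2$ eigenvalues $\frac14+r_j^2$. The error collects the identity term, the parabolic terms and $\frac14h(0)\operatorname{Tr}(I-\Phi(\frac12))$. The integral is absent if $n=0$.

Selberg's factorisation of $\phi$ [Iw, Chapter 11] gives
$$\frac{-\phi'}\phi\Big(\frac12+ir\Big)=2\log b+\sum_{s_0\text{ pole of }\phi}\frac{1-2\operatorname{Re}s_0}{|\frac12+ir-s_0|^2}.$$
Here $b^{-2s}$ is the first exponential in the Dirichlet series of $\phi$. We have $b\ge1$, since $b$ is a product of lower-left matrix entries which are at least $1$ by disjointness of the unit horoballs. The poles with $\operatorname{Re}s_0>\frac12$ correspond to residual eigenvalues, so there are at most $2g-2+n$ of them. Each contributes a term with integral $-2\pi$.

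Hence there is a positive measure $\mu_X$ on $\mathbb R$ such that the difference in the lemma equals $\int h\,d\mu_X+O((g+n)\|\varphi\|_\flat)$. Taking $\varphi=1$ and using (3.1) gives $\int f\,d\mu_X\le CD(X)$. The first two claims follow.

The primitive geodesics of length at most $1$ are simple and disjoint, so there are at most $3g-3+n$ of them. By Mirzakhani's integration formula [Mi1], (V1), (V2) and Lemma 2.1,
$$\mathbb E\sum_{\ell_\gamma\le1}\log^2(2+1/\ell_\gamma)\le C\big(1+(n+1)^2/g\big)\le Cg.$$
The last claim follows by Cauchy–Schwarz. ∎

A *cap* of $X$ is an embedded pair of pants with two cusps and one geodesic boundary. If the boundary has length $\ell$, the *parameter* of the cap is
$$t=4\cosh^2(\ell/4)\in(4,\infty),\qquad\text{so that}\quad dt=\sinh(\ell/2)\,d\ell,\quad \ell\le2\log t.$$
Let $P_t$ be the complete surface obtained by attaching a funnel to the cap. Its group is generated by $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\-t&1\end{smallmatrix}\right)$. We have
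$$\#\{\text{caps of }X\text{ with }t\le L\}\le nL.\tag{3.2}$$
Indeed, place one cusp of the cap at $\infty$ with stabiliser $\langle z\mapsto z+1\rangle$. The simple arc in the cap joining its two cusps determines the cap. This arc lifts to a vertical line ending in a unit horoball of Euclidean diameter $1/t$. Unit horoballs are disjoint, so at most $L$ of them, modulo translation, have diameter at least $1/L$.

## 4. The first two moments

Let $L\ge3$ be an integer. An *observable of size $L$* is a random variable $Y$ of one of two kinds. To each we attach a norm and two functions $w_Y,u_Y$.

- $Y=G_X(\varphi)$ with $\deg\varphi<L$. Its norm is $\|\varphi\|$. Put $w_Y=w_\varphi$ and $u_Y(t)=G_{P_t}(\varphi)$.
- $Y=\sum_{\text{caps }P}\xi(t_P)$, with $\xi$ bounded, measurable and zero for $t>L$. Its norm is $\sup|\xi|$. Put $w_Y=0$ and $u_Y=\xi$.

In both cases $Y$ is a sum of weights of primitive closed geodesics of length at most $L$. A simple nonseparating geodesic has weight $w_Y(\ell)$. The geodesics in a cap, including its boundary, have total weight $u_Y(t)$.

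Put $\theta=n^2/g$ and $dm_0=2\sinh^2(\ell/2)\,d\ell/\ell$, and define
$$\nu(Y)=\int w_Y\,dm_0,\qquad\sigma(Y,Y')=\int w_Yw_{Y'}\,dm_0,$$
$$A(Y)=\frac1{8\pi^2}\int_4^\infty u_Y\,dt,\qquad B(Y,Y')=\frac1{8\pi^2}\int_4^\infty u_Yu_{Y'}\,dt.$$
With $N=n+L$, define
$$\mathcal E_1(L)=(\log N)^9\,\frac{L^5N}g\Big(1+\frac{LN^2}g\Big),\qquad\mathcal E_2(L)=(\log N)^{15}\,\frac{L^8N}g\Big(1+\frac{LN^2}g\Big)^2.$$

**Proposition 4.1.** Let $Y,Y'$ be observables of size $L$ and norm at most $1$. If $n+1\le c_1g$, then
$$\mathbb EY=\nu(Y)+\theta A(Y)+O(\mathcal E_1(L)),$$
$$\mathbb E[YY']=\big(\nu(Y)+\theta A(Y)\big)\big(\nu(Y')+\theta A(Y')\big)+\sigma(Y,Y')+\theta B(Y,Y')+O(\mathcal E_2(L)).$$
Moreover $|A(Y)|+B(Y,Y)\le CL^C$.

*Proof.* Let $F(g)$ be $\mathbb E_{g,n}Y$ or $\mathbb E_{g,n}[YY']$, and let $\rho\in\{1,2\}$ be the number of factors. In Steps 1–3 we fix $n$ and let $g$ vary. Put
$$K=\lceil C_2L\log N\rceil,\qquad R=C_3N\log N,\qquad\Lambda=K^2R,$$
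where $C_2$ is large and $C_3$ is large in terms of $C_2$.

**Step 1: decomposition by types.** Let $g\ge R$. Expand the product as a sum over $\rho$-tuples of geodesics of length at most $L$.

Each connected component $\Xi$ of the union of a tuple is either a simple closed geodesic or fills a subsurface with geodesic boundary. This subsurface has boundary length at most $2\ell(\Xi)$ and area at most $4\ell(\Xi)$; compare [Hi, §4.5]. Indeed, its boundary is obtained by tightening the boundary of a regular neighbourhood of $\Xi$. The regions it contains in the complement of $\Xi$ are discs, punctured discs and annuli, and each has area at most its perimeter.

Let $\Gamma$ be the multicurve formed by all these simple geodesics and boundary geodesics. It is nonempty, has at most $CL$ curves, and has total length at most $4L$. The interiors of the filled subsurfaces are components of $X\setminus\Gamma$.

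The *type* $\tau$ of the tuple is the dual graph of $\Gamma$, decorated with the genera, the cusp labels and the set of filled vertices. The total weight of the tuples that produce a given $\Gamma$ and given filled pieces is a function $\Psi_\tau$. It depends only on the lengths $\ell_e$ of the curves of $\Gamma$ and on the metrics of the filled pieces.

We apply Mirzakhani's integration formula [Mi1], in the form that allows functions of the metrics on the pieces (see also [AM, Part I, §5]). The contribution of $\tau$ to $F$ is
$$F_\tau(g)=\frac1{|\operatorname{Aut}\tau|\,V_{g,n}}\int\Big(\int\Psi_\tau\Big)\prod_{v\text{ unfilled}}V_v(\ell)\prod_e\ell_e\,d\ell_e.\tag{4.1}$$
The inner integral is over the moduli spaces of the filled pieces.

A filled piece has area at most $8L$. It therefore contains at most $e^{CL}$ primitive closed geodesics of length at most $L$; apply [Bu, Lemma 6.6.4], or its cusped version in [Hi, §4.4], to its double. A geodesic of the tuple that is not in $\Gamma$ is nonsimple or crosses the other one. By the collar lemma its length is at least $ce^{-L/2}$. So (3.1) gives
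$$|\Psi_\tau|\le e^{CL}\prod_e\big(1+\log(2+1/\ell_e)\big)^2\cdot\mathbf 1_{\sum\ell_e\le4L}.\tag{4.2}$$
The integral of the right side against $\prod_e e^{2\ell_e}\ell_e\,d\ell_e$ is at most $e^{CL}$. By (V1), $|F_\tau|$ is thus at most $e^{CL}$ times the weight of the corresponding splitting.

**Step 2: polynomial approximation.** There are at most $L^{CL}$ choices for the graph and its filled vertices. Lemma 2.1 applies with $q\le CL$ and $k=K$, for every $g\ge R$. So the types of defect at least $K$ contribute at most $(n+K)^{CL}(R/g)^K$.

Now let $\tau$ have defect $s<K$. Its largest piece is unfilled. Say it has genus $g-i$, with $b\le CL$ boundary curves and $n-a$ cusps. Then $s=2i+a-b$, so $i\le(s+b)/2\le K$.

Changing $g\ge R$ only changes the genus of this piece. It does not change the list of such types, $\operatorname{Aut}\tau$ or $\Psi_\tau$. By (2.1), (4.1) and (4.2),
$$F_\tau(g)=\frac{V_{g-i,b+n-a}}{V_{g,n}}\sum_{d\in\mathbb N^b}x_{\tau,d}\,U_{g-i,b+n-a}(d,0^{n-a}),\qquad\sum_d|x_{\tau,d}|e^{|d|}\le e^{CL}\prod_{v\text{ small}}V_v,\tag{4.3}$$
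where the $x_{\tau,d}$ do not depend on $g$ or $n$. Proposition 2.2 and (2.2) give
$$\|F_\tau\|_K\le e^{CL}(C/R)^s\prod_{v\text{ small}}V_v.$$
Sum over types, using the bound on $W'_s$. Together with the types of large defect, this gives
$$\|F\|_K\le(n+K)^{CL}\le e^{K/2}.$$
Here $C$ does not depend on $C_2$ or $C_3$, so the second inequality holds for large $C_2$. Put $Q(x)=\sum_{j<K}F_jx^j$. Then
$$|F(g)-Q(1/g)|\le e^{K/2}(R/g)^K\le(R/g)^3\qquad(g\ge3R).\tag{4.4}$$

**Step 3: the Markov inequality.** Let $\rho'$ be the number of factors of the first kind. Lemma 3.1, (3.2) and $nL\le\Lambda$ give
$$|F(g)|\le Cg^{\rho'}\Lambda^{\rho-\rho'}\qquad(n+1\le c_1g).\tag{4.5}$$
By (4.4), $\tilde Q(x)=x^{\rho'}Q(x)$ satisfies $|\tilde Q(1/g)|\le C\Lambda^{\rho-\rho'}$ for all integers $g\ge3R$.

We use [CGV, Proposition 3.1]. It states that a polynomial $\tilde Q$ of degree at most $k$ satisfies
$$\sup_{[0,\delta]}|\tilde Q|\le C\sup_{g\in\mathbb N,\ 1/g\le2\delta}|\tilde Q(1/g)|\qquad\text{for }0<\delta\le\frac1{24k}.$$
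Take $\delta=1/(6R)$. The Markov brothers' inequality then gives $|\tilde Q^{(j)}|\le C\Lambda^{\rho-\rho'+j}$ on $[0,\delta]$ for $j\le5$. By Taylor's theorem and (4.4), for $g\ge6R$,
$$|F_j|\le C\Lambda^{\rho+j}\quad(j\le\rho),\qquad\Big|F(g)-\sum_{j\le\rho}F_jg^{-j}\Big|\le\frac{C\Lambda^{2\rho+1}}{g^{\rho+1}}.\tag{4.6}$$
The last inequality also holds for $(n+1)/c_1\le g<6R$. In that range $g\le C\Lambda$, so each term on the left satisfies the bound separately, by (4.5) and the bound on $F_j$. Since $\Lambda\le CL^2N\log^3N$, the remainder in (4.6) is $O(\mathcal E_\rho(L))$.

**Step 4: dependence on $n$.** Only types of defect $s\le j$ contribute to $F_j=F_j(n)$. Group together the types that differ only in the labels of the $a$ cusps outside the largest piece. By (4.3), (2.2) and Proposition 2.2, each group contributes $\binom nag^{-s}$ times a balanced series. Its contribution to $F_j$ is a polynomial in $n\ge0$ of degree at most $a+j-s$.

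A small piece has $a_v\le\chi_v+1\le2\chi_v$. So $a\le2s$, with equality exactly when all the small pieces are caps. Thus $F_j(n)$ is a polynomial of degree at most $2j$. Its $n^{2j}$ term comes only from types that consist of the largest piece, $j$ caps, and loops at the largest vertex. In these types each geodesic of the tuple is one of the loops or lies in one of the caps, and every loop and cap is used.

To leading order in $1/g$, the volume of the largest piece divided by $V_{g,n}$ is $(8\pi^2g)^{-s}\prod\frac{\sinh(\ell/2)}{\ell/2}$, with the product over its boundary components. So these types are weighted by a product measure. Each loop contributes $dm_0$, and each cap contributes
$$\frac{n^2}2\cdot\frac{2\sinh(\ell/2)\,d\ell}{8\pi^2g}=\frac{\theta\,dt}{8\pi^2}.$$
For $\rho=1$ we obtain $F_0=\nu(Y)$ and $[n^2]F_1=A(Y)$. For $\rho=2$ the possibilities are two loops, one shared loop, a loop and a cap, one shared cap, or two caps. This gives
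$$F_0=\nu(Y)\nu(Y')+\sigma(Y,Y'),\qquad[n^4]F_2=A(Y)A(Y'),$$
$$[n^2]F_1=\nu(Y)A(Y')+A(Y)\nu(Y')+B(Y,Y').$$
These are the main terms in the proposition.

To bound the other coefficients, apply the first part of (4.6) with $n$ replaced by $0,L,\dots,2jL$. Lagrange interpolation gives
$$|[n^a]F_j|\le C(L\log L)^{3(\rho+j)}L^{-a}.\tag{4.7}$$
For $1\le j\le\rho$, the terms of $F_j(n)g^{-j}$ of degree less than $2j$ in $n$ therefore total at most
$$C(L\log L)^{3(\rho+j)}(N/L)^{2j-1}g^{-j}\le C\mathcal E_\rho(L).$$
Finally, (4.7) bounds $\nu(Y)$ and $A(Y)$, and then $B(Y,Y)$, by $CL^C$. ∎

## 5. Caps and smooth test functions

**Lemma 5.1.** The surface $P_t$ has exactly one eigenvalue $\frac14-y(t)$ below $\frac14$. We have $c\le ty(t)\le C$, and $ty(t)\to1$ as $t\to\infty$. For every $\eta\in(0,\frac12)$:

(a) for fixed $t$, $\;G_{P_t}(x^k)=f(i\sqrt{y(t)})^{k+1}+O_{t,\eta}(f(i\eta)^k)$;

(b) there is $t_\eta$ such that $\int_{t_\eta}^\infty|G_{P_t}(x^k)|\,dt\le C_\eta f(i\eta)^k$ for all $k\ge0$.

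Finer asymptotics for $y(t)$ follow from the work of Soares on Hecke groups [So].

*Proof.* Put $\omega=\sqrt t>2$, $\mathsf a(z)=z+\omega$ and $\iota(z)=-1/z$. The group of $P_t$ is conjugate to the free group on $\mathsf a$ and $\iota\mathsf a\iota$. Its hyperbolic conjugacy classes are represented by the words
$$\iota\mathsf a^{k_1}\iota\mathsf a^{k_2}\cdots\iota\mathsf a^{k_{2j}},\qquad j\ge1,\quad k_i\ne0.$$
Each class is represented by between $1$ and $j$ of these words.

The map $\iota\mathsf a^k$ sends $[-1,1]$ into itself. Its derivative there lies between $(|k|(\omega+1))^{-2}$ and $(|k|(\omega-1))^{-2}$. The derivative of a hyperbolic element $\gamma$ at its attracting fixed point is $e^{-\ell(\gamma)}$. Summing over all hyperbolic classes, for real $s>\frac12$ we get
$$\sum_{j\ge1}\frac1j\Big(\frac{2\zeta(2s)}{(\omega+1)^{2s}}\Big)^{2j}\le\sum_\gamma e^{-s\ell(\gamma)}\le\sum_{j\ge1}\Big(\frac{2\zeta(2s)}{(\omega-1)^{2s}}\Big)^{2j}.\tag{5.1}$$
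So the middle series has abscissa of convergence $\frac12+r$ with $r>0$, and
$$(\omega-1)^{1+2r}\le2\zeta(1+2r)\le(\omega+1)^{1+2r}.\tag{5.2}$$

Let $Z$ be the Selberg zeta function of $P_t$. We use the following consequences of its factorisation [BJP, Theorem 4.1]. The function $Z$ is holomorphic in $\operatorname{Re}s>\frac12$. Its zeros there correspond, with multiplicity, to the eigenvalues $s(1-s)$. It is $O(e^{C|s|^3})$ in closed vertical strips of that half-plane, with constants depending on $t$ and the strip.

Write $\gamma_0$ for the primitive root of $\gamma$. The series
$$\frac{Z'}Z(s)=\sum_\gamma\frac{\ell(\gamma_0)}{2\sinh(\ell(\gamma)/2)}e^{-(s-1/2)\ell(\gamma)}$$
has positive coefficients and abscissa $\frac12+r$. By Landau's theorem, $Z(\frac12+r)=0$. So $\frac14-r^2$ is an eigenvalue, and $r\le\frac12$. By [BMM] it is simple and is the only eigenvalue below $\frac14$. Thus $y(t)=r^2$.

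We have $1/r\le2\zeta(1+2r)\le1/r+2$. So (5.2) first gives $r\le C/\omega$, and then $r\ge c/\omega$ and $r\omega\to1$.

(a) We may assume $\eta<r$. By Fourier inversion,
$$G_{P_t}(x^k)=\frac1{2\pi i}\int_{\operatorname{Re}s=2}f\big(i(s-\tfrac12)\big)^{k+1}\frac{Z'}Z(s)\,ds.$$
The function $Z(s)/(s-\frac12-r)$ has no zeros in $\operatorname{Re}s>\frac12$, and $|Z|$ is bounded below on $\operatorname{Re}s=2$. Apply the Borel–Carathéodory inequality to its logarithm on discs centred on $\operatorname{Re}s=2$. This shows that its logarithmic derivative is $O_{t,\eta}(|s|^3)$ for $\frac12+\eta\le\operatorname{Re}s\le2$. Moving the contour to $\operatorname{Re}s=\frac12+\eta$ proves (a).

(b) Shifting the contour in the definition of $\check h$ gives $|\check h_{x^k}(u)|\le C_\eta f(i\eta)^ke^{-\eta|u|}$. Hence
$$|G_{P_t}(x^k)|\le C_\eta f(i\eta)^k\sum_\gamma e^{-(1+\eta)\ell(\gamma)/2}.$$
By (5.1), the sum is $O_\eta(t^{-1-\eta})$ for large $t$. ∎

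Call a linear map $\mathcal L$ from polynomials to a Banach space *tempered* if $\|\mathcal L\varphi\|\le M(1+\deg\varphi)^M\|\varphi\|$ for some $M$. Expansion in the Chebyshev polynomials $\mathsf C_k$ of $[0,1]$ extends such a map continuously to $C^\infty[0,1]$.

A scalar tempered map is therefore a distribution supported in $[0,1]$. By [CGTV, Lemma 4.9], if $|\mathcal L(x^k)|=O(x_0^k)$, then its support lies in $[0,x_0]$. We call this the *support criterion*.

For $Y=G_X(\varphi)$ write $\nu(\varphi)$, $A(\varphi)$ and $u_\varphi$ for the associated quantities.

**Lemma 5.2.** The maps $\nu$, $A$, $\varphi\mapsto w_\varphi\in L^2(m_0)$ and $\varphi\mapsto u_\varphi\in L^2(dt)$ are tempered. Let $\varphi\in C^\infty[0,1]$ vanish near $[0,f(0)]$, and put $H(y)=h_\varphi(i\sqrt y)$. Then their extensions satisfy
$$\nu(\varphi)=H(\tfrac14),\qquad w_\varphi=0,\qquad u_\varphi(t)=H(y(t))\ \text{ a.e.},\qquad A(\varphi)=\frac1{8\pi^2}\int_4^\infty H(y(t))\,dt.$$

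*Proof.* For a polynomial $\varphi$ of degree less than $L$,
$$\nu(\varphi)=\int_0^\infty\sum_{k\ge1}\frac{2\sinh^2(\ell/2)}{\sinh(k\ell/2)}\check h_\varphi(k\ell)\,d\ell,\qquad h_\varphi(i/2)=\int_0^\infty2\cosh(\ell/2)\check h_\varphi(\ell)\,d\ell.$$
The sum $\sum_{k\ge2}\sinh^2(\ell/2)/\sinh(k\ell/2)$ is bounded. Together with (3.1), this gives
$$|\nu(\varphi)-h_\varphi(i/2)|+\|w_\varphi\|_{L^2(m_0)}\le CL\|\varphi\|_\flat.$$
So $\nu$ and $w$ are tempered. For the smooth $\varphi$ in the statement, the Chebyshev partial sums have $\|\cdot\|_\flat$ decaying faster than any power of their degree. This proves the first two identities.

The maps $A$ and $u$ are tempered by Proposition 4.1. So for some $M$, the sum $\sum_k(1+k)^{-M}|u_{\mathsf C_k}(t)|^2$ is finite for almost every $t$. For such $t$ the scalar map $\varphi\mapsto u_\varphi(t)$ is tempered. Its extension agrees almost everywhere with the $L^2$-valued extension, since both are given by the same Chebyshev series. By Lemma 5.1(a) and the support criterion, the distribution $\varphi\mapsto u_\varphi(t)-h_\varphi(i\sqrt{y(t)})$ is supported in $[0,f(0)]$. This proves the third identity.

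Choose $\eta>0$ such that $\varphi$ vanishes near $[0,f(i\eta)]$. Choose $t_1\ge t_\eta$ such that $y(t)\le\eta^2$ for $t\ge t_1$. The map $\varphi\mapsto8\pi^2A(\varphi)-\int_4^{t_1}u_\varphi\,dt$ is tempered. By Lemma 5.1(b) and the support criterion, it is supported in $[0,f(i\eta)]$. This proves the fourth identity. ∎

We can now compare eigenvalues with caps.

**Proposition 5.3.** Let $\psi$ be a smooth function on $[0,\infty)$ that vanishes near $0$ and is constant near $\infty$. For $0<\varepsilon<\frac14$ put
$$\Sigma=\sum_{0<\lambda_j<1/4}\psi\Big(\frac{\frac14-\lambda_j}\varepsilon\Big),\qquad\Sigma'=\sum_{\text{caps }P}\psi\Big(\frac{y(t_P)}\varepsilon\Big).$$
If $n+1\le c_1g$, then
$$\Big|\mathbb E\Sigma-\frac\theta{8\pi^2}\int_4^\infty\psi\Big(\frac{y(t)}\varepsilon\Big)dt\Big|\le C_\psi\,\mathcal E_1(1/\varepsilon),\qquad\mathbb E(\Sigma-\Sigma')^2\le C_\psi\,\mathcal E_2(1/\varepsilon).$$

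*Proof.* Define $\varphi\in C^\infty[0,1]$ by $\varphi=0$ on $[0,f(0)]$ and $h_\varphi(i\sqrt y)=\psi(y/\varepsilon)=:H(y)$. Then $\|\varphi^{(j)}\|\le C_{\psi,j}\varepsilon^{-j}$ for every $j$. By Lemma 5.1, $\Sigma'$ is an observable of size $L=\lceil C_\psi/\varepsilon\rceil$.

By Jackson's theorem we can write $\varphi=\sum_{k\ge0}\varphi_k$, where $\deg\varphi_k<2^kL$ and $\|\varphi_k\|\le C_{\psi,j}2^{-jk}$ for every $j$. By the Markov brothers' inequality this series converges in $C^\infty[0,1]$. By Lemma 3.1,
$$\sum_kG_X(\varphi_k)=\Sigma+H(\tfrac14)\qquad\text{in }L^2(\mathbb P_{g,n}).$$

Apply Proposition 4.1 to each of the observables $G_X(\varphi_k)$ and $\Sigma'$, and to each pair of them, and sum. The errors are summable, because $\mathcal E_\rho(2^kL)\le2^{Ck}\mathcal E_\rho(L)$. The main terms are given by Lemma 5.2. This proves the first estimate.

For $Y=\Sigma+H(\frac14)-\Sigma'$, Lemma 5.2 gives $\nu(Y)=H(\frac14)$ and $A(Y)=\sigma(Y,Y)=B(Y,Y)=0$. Hence
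$$\mathbb EY=H(\tfrac14)+O_\psi(\mathcal E_1),\qquad\mathbb EY^2=H(\tfrac14)^2+O_\psi(\mathcal E_2).$$
Expanding $\mathbb E(Y-H(\frac14))^2$ and using $\mathcal E_1\le\mathcal E_2$ proves the second estimate. ∎

## 6. Proofs of the theorems

### Proof of Theorem 1

We may assume that $g$ is large, that $n^2\le g\varepsilon$, and that $\varepsilon^{-6}\le g$. Otherwise the bound is trivial for large $C$. Under these assumptions $n+1\le c_1g$. With $L=1/\varepsilon$ we also have $N\le g$ and $LN^2\le Cg$.

Choose $0\le\psi\le1$ with $\psi=0$ on $[0,\frac12]$ and $\psi=1$ on $[1,\infty)$. By Lemma 5.1, $\int\psi(y(t)/\varepsilon)\,dt\le C/\varepsilon$. Proposition 5.3 now gives
$$\mathbb P\big(\lambda_1\le\tfrac14-\varepsilon\big)\le\mathbb E\Sigma\le\frac{Cn^2}{g\varepsilon}+C(\log g)^9\,\frac{n+\varepsilon^{-1}}{g\varepsilon^5}.\qquad∎$$

### Proof of Theorem 2

Let $g^\alpha\le n=o(\sqrt g)$ with $\alpha>\frac7{15}$, and put $\varepsilon=n^2/(8\pi^2g)$. Then $\varepsilon\to0$ and $1/\varepsilon\le Cg^{1/15}$.

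**Lemma 6.1.** The points $\varepsilon t_P$, where $P$ runs over the caps of $X$, converge in distribution to a Poisson process of intensity $1$ on $[0,\infty)$.

*Proof.* Fix $x>0$. Put $t_*=x/\varepsilon$ and $\ell_*=2\log t_*$. Call a cap *short* if $t\le t_*$. Its boundary then has length at most $\ell_*$.

Let $D_k$ count the ordered $k$-tuples of pairwise disjoint short caps. By Mirzakhani's integration formula and (2.4), the intensity measure of these tuples is
$$\frac{n!}{2^k(n-2k)!}\,\frac{V_{g,n-k}(\ell_1,\dots,\ell_k,0,\dots,0)}{V_{g,n}}\prod_j\ell_j\,d\ell_j=(1+o(1))\prod_j\varepsilon\,dt_j.\tag{6.1}$$
Let $D_k^*$ count those tuples for which some other short cap meets a member of the tuple. We claim that $\mathbb ED_k^*\to0$.

If two distinct caps meet, their boundaries cross. So for a tuple counted by $D_k^*$, the complement $X'$ of its caps contains a simple geodesic arc of length at most $\ell_*$ with both ends on $\partial X'$. This arc and the boundary curves it touches determine an embedded pair of pants in $X'$. One or two of its boundary geodesics are interior to $X'$, and they have total length at most $4\ell_*$.

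The surface $X'$ has type $(g,n-k)$. The ways to remove from it a pair of pants adjacent to a given boundary curve are those indexing the three sums in (R3). By (V2) and Lemma 2.1, the volumes of what remains, at zero boundary lengths, sum to at most $C(n/g)V_{g,n-k}$. By (V1), integration over the new lengths costs a factor of at most $C\ell_*e^{2\ell_*}$. Hence
$$\mathbb ED_k^*\le C_{k,x}\,\frac ng\,t_*^4\log t_*\le C_{k,x}\,g^{-1/2+4/15}\log g\longrightarrow0.$$

Let $\mathcal B$ be the event that two distinct short caps meet. Then $\mathbf 1_{\mathcal B}\le D_1^*$, so $\mathbb P(\mathcal B)\to0$. Also $D_k\mathbf 1_{\mathcal B}\le D_k^*+D_{k+1}^*$. Indeed, a tuple not counted by $D_k^*$ can be extended by one of the two meeting caps.

Replace the point process by the empty process on $\mathcal B$. By (6.1) and these bounds, the $k$-th factorial moment measure of the modified process on $[0,x]$ converges to Lebesgue measure on $[0,x]^k$, for every $k$. The method of moments gives the Poisson limit. ∎

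With $L=1/\varepsilon$ we have $N\asymp n$ and $LN^2\asymp g$. Therefore
$$\mathcal E_2(1/\varepsilon)\le C(\log g)^{15}\,\frac{g^7}{n^{15}}\longrightarrow0.$$
Let $\psi$ be as in Proposition 5.3. That proposition gives $\Sigma-\Sigma'\to0$ in probability.

By Lemma 5.1, $\psi(y(t)/\varepsilon)-\psi(1/(\varepsilon t))\to0$ uniformly in $t$, and both terms vanish for $\varepsilon t\ge C_\psi$. By Lemma 6.1, $\Sigma'$ therefore converges in distribution to $\sum_{x\in\Pi}\psi(1/x)$, where $\Pi$ is a Poisson process of intensity $1$ on $[0,\infty)$. The same then holds for
$$\Sigma=\sum_j\psi(1/x_j),\qquad x_j=\frac{\varepsilon}{\frac14-\lambda_j}.$$

The functions $x\mapsto\psi(1/x)$ are exactly the smooth compactly supported functions on $[0,\infty)$ that are constant near $0$. They are dense in $C_c[0,\infty)$. So the process $(x_j)$ converges in distribution to $\Pi$.

Finally, $\lambda_1\ge\frac14-x\varepsilon$ holds exactly when no $x_j$ lies in $[0,1/x)$. The probability of this event tends to $e^{-1/x}$. ∎
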